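# ON THE NUMBER OF ATYPICAL HODGE CLASSES ALONG A CURVE

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Consider a smooth projective family $X\to S$ over a nonsingular complex curve, and fix an integer $p$. At a very general point $s$, every Hodge class in $H^{2p}(X_s,\mathbb Z)$ has a finite monodromy orbit. At countably many points other Hodge classes may appear. By the theorem of Cattani, Deligne and Kaplan [8], only finitely many points carry such a class of norm at most $K$. We ask how their number grows with $K$.

In a pencil of quartic surfaces, being Hodge is one equation on $s$, and the number grows like a power of $K$. In a pencil of quintics there are four equations for one unknown. In such *atypical* situations, the Zilber–Pink conjecture of Klingler [11] and Baldi–Klingler–Ullmo [2] predicts that the number stays bounded. The best general result known to us is due to Urbanik [17], who bounds the number of isolated atypical points by $O_\epsilon(K^\epsilon)$, on a base of any dimension. On a curve, we prove the bound $(\log K)^C$.

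This falls short of finiteness. We also do not treat bases of higher dimension, or the question, raised in [8], of the field of definition of Hodge loci. Our count includes transcendental points, should there be any.

Let $\mathcal V$ be a polarized variation of integral Hodge structures of weight $0$ on a connected nonsingular complex algebraic curve $S$, with polarization $Q$. Let $G$ be the identity component of the Zariski closure of the monodromy group, and $\mathfrak g$ its Lie algebra. For $u$ a Hodge class at $s$, put
$$\kappa(s,u)=\dim\,(\mathfrak g u+F^0_s)/F^0_s .$$
This is the number of conditions that $u$ imposes on the $G$-orbit of the Hodge filtration. Call $u$ *atypical* if $\kappa(s,u)\ge2$.

**Theorem 1.1.** *There is a constant $C$, depending on $\mathcal V$, such that for all $K\ge3$ at most $(\log K)^C$ points of $S$ carry an atypical integral Hodge class $u$ with $Q(u,u)\le K$.*

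Hodge tensors are covered by applying the theorem to tensor constructions on $\mathcal V$.

**Corollary 1.2.** *Suppose that $G$ is the special orthogonal group of $Q$ and that $F^0$ has codimension at least $2$. Then at most $(\log K)^C$ points carry a nonzero integral Hodge class with $Q(u,u)\le K$.*

**Proof:** Here $\mathfrak gu=u^\perp$ is a complement to $\mathbb Cu\subset F^0$. Hence $\kappa(s,u)=\operatorname{codim}F^0$.

This applies to Lefschetz pencils of surfaces of degree at least $5$ in $\mathbb P^3$, by [9, 4.4]. It also applies to the rank five variation of the Dwork sextic [10], whose Hodge points are the subject of [14, Problem 27].

**Corollary 1.3.** *Take such a pencil of surfaces over a number field $k$. If a smooth fibre $X_s$ has a nonzero primitive divisor class $u$ with $-u^2\le K$, then $[k(s):k]\le(\log K)^C$.*

**Proof:** Each conjugate of $X_s$ over $k$ has such a class. Apply 1.2.

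For these pencils, finiteness would therefore follow from a bound as weak as $K\le\exp([k(s):k]^\epsilon)$ for the least such $K$, with one $\epsilon<1/C$.

The same method applies to normal functions.

**Theorem 1.4.** *Let $\nu$ be a non-torsion admissible normal function on $S$, for a polarized variation $\mathcal H$ of weight $-1$. Assume that on no finite étale cover does $\mathcal H_{\mathbb Q}$ have a nonzero constant part or a subvariation of rank $2$. Then for $K\ge3$ there are at most $(\log K)^C$ points where $\nu$ is torsion of order at most $K$.*

Rank $2$ has to be excluded because of sections of elliptic surfaces. The theorem applies, for instance, to a non-torsion Ceresa normal function in a one-parameter family of curves of genus at least $3$ with Zariski dense symplectic monodromy.

Polylogarithmic counts of rational points are known for Pfaffian sets, by Binyamini–Novikov–Zak [5], and for compact pieces of leaves of foliations over number fields, by Binyamini [3]. Here the differential equation may have transcendental coefficients, and the points may run into the cusps. We use the integrality of the monodromy in place of the arithmetic of the equation.

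Some of the ideas are borrowed. The interpolation determinant is that of Bombieri–Pila [6]. Pairing such an argument with a polynomial zero estimate follows Masser [12], and the use of division is in the spirit of Binyamini–Novikov [4]. Lemma 2.4 is a quantitative form of the one-variable case of [8, §4].

## 2. Notation. Reduction to a local statement

**2.1.** The letter $C$ denotes constants depending only on the fixed data. Its value may change from line to line.

After passing to a finite étale cover, we assume that the monodromy group $\Gamma$ lies in $G$ and that the local monodromies are unipotent. Let $V_{\mathbb Z}=\mathbb Z^n$ be the fibre of the local system and $V=V_{\mathbb Z}\otimes\mathbb C$. The norm $|\cdot|$ on $V$ is a fixed one, not the Hodge norm.

Let $\tilde S$ be the universal cover and $\bar S$ the smooth completion of $S$. The subspace $F^0$ defines a holomorphic map $\Phi$ from $\tilde S$ to a Grassmannian of $V$.

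**2.2.** Sections 3 and 4 use only the following properties.

(a) $G$ is connected and $\mathfrak g=[\mathfrak g,\mathfrak g]$.

(b) $\Phi(\tilde S)$ lies in one $G(\mathbb C)$-orbit $\mathcal O$.

(c) Each point of $\bar S$ has a local coordinate $t=e^{2\pi iz}$, $z=x+iy$, in which
$$\Phi(z)=e^{zN}\Psi(t).$$
Here $N\in\mathfrak g_{\mathbb Q}$ is nilpotent and $\Psi$ is holomorphic near $|t|\le1$. At points of $S$, $N=0$.

In the situation of 1.1 these follow from Deligne's semisimplicity theorem, the theorem of the fixed part and the nilpotent orbit theorem [1], [15].

For $F\in\mathcal O$ and $v\in F$, put $\kappa(F,v)=\dim(\mathfrak gv+F)/F$. This number is invariant under $G$. We assume $G\ne1$, since otherwise there is nothing to count.

**Theorem 2.3.** *Assume (a), (b), (c), and fix a coordinate as in (c). For $H\ge3$ consider the pairs $(z,u)$ with*
$$0\le x\le1,\quad y\ge100,\quad u\in V_{\mathbb Z}\cap\Phi(z),\quad \kappa(\Phi(z),u)\ge2,\quad |u|\le H,$$
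*and such that $y\le H$ or $Nu=0$. At most $(\log H)^C$ values of $z$ occur.*

**Lemma 2.4.** *In the situation of 1.1, let $u$ be an integral Hodge class at $z$, with $0\le x\le1$, $y\ge1$ and $Q(u,u)\le K$. Then $|u|\le K^C$, and either $y\le CK$ or $Nu=0$.*

**Proof:** For bounded $y$ this follows from compactness, so let $y$ be large. Let $W$ be the weight filtration of $N$ and $F_\infty$ the limit Hodge filtration.

We use the $SL(2)$-orbit theorem [15], as recalled in [8, 3.4–3.6]. It gives a real splitting $V=\bigoplus V_\ell$ of $W$, with $NV_\ell\subset V_{\ell-2}$. If $e(y)$ acts on $V_\ell$ by $y^{\ell/2}$, then $F_z=e(y)e^{zN}F_\infty$ tends to a polarized Hodge filtration $F_\sharp$. The pairs $(W,F_\infty)$ and $(W,F_\sharp)$ are mixed Hodge structures. By [8, 3.10], $N$ kills $V_{\mathbb R}\cap W_0\cap F^0_\sharp$.

The filtration $F_{iy}$ is a rational function of $y^{-1/2}$, and $F_z=e^{(x/y)N}F_{iy}$. So $F_z$ is within $Cy^{-1/2}$ of $F_\sharp$. By (c), $e(y)\Phi(z)$ is within $y^Ce^{-2\pi y}$ of $F^0_z$, and likewise for the rest of the filtration. Put $u'=e(y)u$. Since $e(y)$ preserves $Q$, we have $|u'|\le C\sqrt K$. Hence $|u|\le y^C\sqrt K$, which settles the case $y\le CK$.

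Now let $y/K$ be large. If $u\notin W_0$, it has a nonzero image in the lattice of some $\mathrm{Gr}^W_\ell$ with $\ell\ge1$. Then $|u'|\ge y^{1/2}/C$, which is impossible. So $u'$ lies in $V_{\mathbb R}\cap W_0$.

As $u'$ is within $C\sqrt{K/y}$ of $F^0_\sharp$, we get $|Nu'|\le C\sqrt{K/y}$. The vectors $Nu'$ and $Nu$ have the same image in $\mathrm{Gr}^W_{-2}$. That image lies in a fixed lattice, so it vanishes.

Thus $Nu'$ is a real vector of $W_{-3}$, within $\sqrt K\,y^Ce^{-2\pi y}$ of $F_z^{-1}$. Since $V_{\mathbb R}\cap W_{-3}\cap F_\sharp^{-1}=0$, both $|Nu'|$ and $|Nu|$ are at most $\sqrt K\,y^Ce^{-2\pi y}$. By integrality, $Nu=0$.

It follows that $u\in\Psi(t)$, so $u$ is within $C|t||u|$ of $F^0_\infty$. The map $V_{\mathbb R}\cap W_0\to\mathrm{Gr}^W_0\oplus V/F_\infty^0$ is injective, and $u,u'$ agree in $\mathrm{Gr}_0^W$. Therefore $|u|\le C(\sqrt K+|t||u|)$, and $|u|\le C\sqrt K$.

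**2.5. Proof of 2.3 $\Rightarrow$ 1.1:** Cover $\bar S$ by finitely many discs $|t|<e^{-200\pi}$, with coordinates as in (c). Discard their centres. By 2.4, Theorem 2.3 applies in each disc with $H=K^C$.

**2.6. Proof of 2.3 $\Rightarrow$ 1.4:** Let $0\to\mathcal H\to\mathcal V\to\mathbb Z\to0$ be the extension defined by $\nu$, and $V'\subset V$ the fibre of $\mathcal H$. Property (c) is part of admissibility.

The kernel of the action of $G$ on $V'$ is a vector group $U\subset V'$, and $G/U$ is semisimple. By [1], $U$ is a rational subvariation. It has no constant part, so $[\mathfrak g,U]=U$. This gives (a).

In $V/U$ there is a unique invariant vector lifting $1$. By the theorem of the fixed part it lies in $F^0$ at every point. Since $\nu$ is not torsion, $U\ne0$. Moreover $U$ acts transitively on the lifts of this vector to $V$, so (b) follows from the pure case.

If $\nu$ has order $m$ at $z$, some $u\in V_{\mathbb Z}\cap\Phi(z)$ lifts $m$. As $\mathfrak gu\supset U$, we have $\kappa\ge\frac12\dim U\ge2$.

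Write $u=m\,v(z)$, where $v(z)$ is the unique real lift of $1$ in $\Phi(z)$. Define $v_0(y)$ in the same way for $e^{iyN}\Psi(0)$. It solves a real linear system with coefficients polynomial in $y$. Hence $v_0$ is a rational function of $y$, and
$$e^{-xN}v(z)=v_0(y)+O(y^Ce^{-2\pi y}).$$
By the theorem of Brosnan–Pearlstein on the limit grading [7, §3], $v_0(y)$ converges to a vector killed by $N$. Being rational, it converges at rate $O(1/y)$.

So $|u|\le Cm$ and $|Nu|\le Cm/y$. In particular $Nu=0$ when $y>Cm$. We conclude as in 2.5.

**2.7. Plan of the proof of 2.3.** Suppose that the classes $u$ lie on an irreducible cone $Y\subset V$. For a general filtration, the atypical vectors have codimension at least two in $Y$. As $z$ varies they sweep out a set of codimension at least one. Integer points of this set lie on a hypersurface of small degree (3.4), which allows an induction on $\dim Y$.

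The degrees of the successive cones grow with $H$. We must therefore know that an equation of degree $\delta$ cannot be extremely small along the period curve (3.3). Near a cusp we also need the Newton polygon of that equation (4.5).

## 3. Preliminaries

**3.1.** We use the two-constants theorem in the following form. Let $\Omega$ be a connected complex manifold, $B\subset\Omega$ a nonempty open set and $B'\subset\Omega$ a compact set. There is $\theta>0$ such that, for all $m\ge0$, a holomorphic function bounded by $1$ on $\Omega$ and by $e^{-m}$ on $B$ is bounded by $e^{-\theta m}$ on $B'$.

Fix a finite symmetric generating set of $\pi_1(S)$, and use it to measure length in $\Gamma$. The next lemma is a standard consequence of expansion.

**Lemma 3.2.** *Let $\delta\ge2$. A polynomial of degree at most $\delta$ in the matrix entries, which vanishes at all elements of $\Gamma$ of length at most $C\log\delta$, vanishes on $G$.*

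**Proof:** Let $g=\dim G$, and let $\Gamma_\ell$ be the reduction of $\Gamma$ modulo a large prime $\ell$. Because $G$ is connected and perfect, two theorems apply. By Nori [13, 5.1], $\Gamma_\ell$ has bounded index in $G(\mathbb F_\ell)$, so $|\Gamma_\ell|\ge\ell^g/C$. By Salehi Golsefidy–Varjú [16], the Cayley graphs of the $\Gamma_\ell$ are expanders, so their diameters are at most $C\log\ell$.

Choose a linear map $\mathrm{pr}:M_n\to\mathbb A^g$ with integer coefficients which is finite on $G$. For large $\ell$, its fibres on $\Gamma_\ell$ have bounded size.

Suppose that the polynomial does not vanish on $G$. By Bézout's theorem, the images under $\mathrm{pr}$ of its zeros in $\Gamma$ lie on a hypersurface of degree at most $C\delta$. These images are integer points, so we may take an equation with coprime integer coefficients.

If the zeros include all elements of length at most $C\log\ell$, the reduced equation has at least $\ell^g/C$ solutions in $\mathbb F_\ell^g$. It has at most $C\delta\ell^{g-1}$. We get a contradiction by taking $\ell$ between $C'\delta$ and $2C'\delta$, with $C'$ large.

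Let $\mathcal A^\circ$ be the set of nonzero Plücker vectors of points of $\mathcal O$, and $\mathcal A$ its closure, an irreducible cone. For a homogeneous polynomial $q$ and a subspace $F$ with Plücker vector $p$, put
$$|q|(F)=|q(p)|/|p|^{\deg q},\qquad \|q\|=\sup_{\mathcal O}|q| .$$

**Proposition 3.3.** *Let $B\subset\tilde S$ be open and nonempty. There is $C$ such that, for $\delta\ge2$ and $q$ homogeneous of degree at most $\delta$,*
$$\sup_B|q|\circ\Phi\ \ge\ e^{-\delta^C}\|q\| .$$

**Proof:** Assume that $B$ is relatively compact and $\|q\|\ne0$. Put
$$m(q)=\log\|q\|-\log\sup_B|q|\circ\Phi\ \in[0,\infty].$$
Choose a holomorphic Plücker lift of $\Phi$ on a relatively compact connected open set containing $\bar B$ and its translates by the generators. We may take its norm to be bounded above and below. For a generator $\gamma$, 3.1 gives
$$m(q\circ\gamma)\ge\theta\,m(q)-C\delta.$$
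Iterating, we find for $\gamma$ of length at most $C\log\delta$ that
$$m(q)\le\delta^C\big(m(q\circ\gamma)+\delta\big).$$
It is therefore enough to find one such $\gamma$ with $m(q\circ\gamma)\le\delta^C$.

Fix a unit Plücker vector $p_0$ over a point of $B$, and a compact neighbourhood $\Omega$ of $1$ in $G(\mathbb C)$. The image of $\Omega p_0$ contains an open subset of $\mathcal O$. Apply 3.1 along finite chains of charts on a resolution of $\bar{\mathcal O}$. This gives
$$\|q\|\le C^\delta\sup_{g\in\Omega}|q(gp_0)|.$$

Let $\mu(g)$ be the vector of all monomials of degree at most $n\delta$ in the entries of $g$. It has at most $\delta^C$ coordinates, and $q(gp_0)$ is a linear function of it. By 3.2, the vectors $\mu(\gamma)$, for $\gamma$ of length at most $C\log\delta$, span the same space as $\mu(G)$.

Choose a basis among them. Its vectors are integral, with entries at most $e^{\delta^C}$, and some maximal minor is a nonzero integer. By Cramer's rule, each $\mu(g)$ with $g\in\Omega$ is a combination of the basis vectors with coefficients at most $e^{\delta^C}$.

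So $|q(\gamma p_0)|\ge e^{-\delta^C}\|q\|$ for one of these $\gamma$. Since $\|q\circ\gamma\|\le e^{\delta^C}\|q\|$, the proposition follows.

For the next statement, let $Y\subset V$ be an irreducible closed cone of dimension $w\ge1$, and put $k=\max(w-2,0)$. Let $\Lambda$ be the space of $k$-tuples $\lambda$ of linear forms on $V$, with the supremum norm on coefficients.

**Proposition 3.4.** *There is a constant $A$, depending only on $n$, with the following property. Let $b\ge2$ be an integer and $0\le\eta\le\frac12$. Let $\rho(\tau,\lambda)$ be holomorphic in $\tau$ near $|\tau|\le1$, and polynomial of degree at most $b$ in $\lambda\in\Lambda$. Assume that*

*(i) $|\rho|\le e^b$ for $|\tau|\le1$, $|\lambda|\le1$;*

*(ii) $|\rho(\tau_0,\lambda^0)|\ge1$ for some $|\tau_0|\le\frac14$, $|\lambda^0|\le1$.*

*Consider the pairs $(\tau,u)$ with $|\tau|\le\frac14$, $u\in V_{\mathbb Z}$, $|u|\le e^b$, and*
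$$|\rho(\tau,\lambda)|\le\eta^{\,b^A}\max(1,|\lambda|)^b\quad\text{whenever }\lambda(u)=0. \tag{3.4.1}$$
*Then there are a set $Z\subset\mathbb C$ of at most $b^A$ points and a homogeneous polynomial $P$ of degree at most $b^A$, not identically zero on $Y$, such that each pair satisfies $\operatorname{dist}(\tau,Z)\le\eta$ or $P(u)=0$.*

**Proof:** In this proof the constants depend only on $n$, and $A$ is chosen last.

Put $q(\tau)=\rho(\tau,\lambda^0)$. Let $Z$ be its zero set in $|\tau|\le\frac12$, and $\Pi$ the monic polynomial with these zeros and their multiplicities. Jensen's formula gives $\deg\Pi\le Cb$.

The function $q/\Pi$ is bounded by $e^{Cb}$ on the unit disc. It has no zero in $|\tau|\le\frac12$, and has modulus at least $1$ at $\tau_0$. By Harnack's inequality,
$$|q|\ge e^{-Cb}|\Pi|\qquad\text{for }|\tau|\le\tfrac14. \tag{3.4.2}$$

From now on consider only the pairs with $\operatorname{dist}(\tau,Z)>\eta$. For them $q(\tau)\ne0$ and $|q(\tau)|\ge\eta^{Cb}$. If $k=0$, this contradicts (3.4.1), and we take $P=1$. So assume $k\ge1$.

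*Division.* Let $\ell_1,\dots,\ell_n$ be the coordinate forms on $V$. For $\xi=(\xi_1,\dots,\xi_k)$ put
$$f_i(\xi,T)=T^{b+1}\rho\big(\tau,\ \lambda_1^0-\xi_1\ell_i/T,\ \dots,\ \lambda_k^0-\xi_k\ell_i/T\big).$$
This is a homogeneous polynomial of degree $b+1$ in $(\xi,T)$, divisible by $T$. Its leading term in $T$ is $qT^{b+1}$. The absolute values of its coefficients have sum at most $e^{Cb}$.

Take one of our pairs and put $\xi=\lambda^0(u)$. If $u_i\neq0$, then $|u_i|\ge1$, and the forms $\lambda_j^0-\xi_j\ell_i/u_i$ vanish at $u$. If $u_i=0$, then $f_i(\xi,u_i)=0$. In both cases
$$|f_i(\xi,u_i)|\le\eta^{\,b^A}e^{Cb^2}.$$

Define $r_{i,0}=1$ and $r_{i,a+1}=qTr_{i,a}-c_{i,a}f_i$, where $c_{i,a}(\xi)$ is the coefficient of $T^b$ in $r_{i,a}$. Then $r_{i,a}$ is homogeneous of degree $a$, has degree at most $b$ in $T$, and satisfies $q^aT^a\equiv r_{i,a}$ modulo $f_i$. The remainder and the quotient have coefficients of total size at most $e^{Cba}$.

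Choose $w$ coordinates that are algebraically independent on $Y$. Let $\mathcal P$ be the space of forms of degree $D\ge b$ in them, with the Hermitian norm making the monomials orthonormal. Its dimension $M$ is at least $D^{k+1}/n!$.

Apply the division to each monomial of $P\in\mathcal P$. At our pairs we obtain
$$q(\tau)^DP(u)=\sum_{\alpha,\beta}g_{\alpha\beta}(\tau)\,\xi^\alpha u^\beta+O\big(\|P\|\,\eta^{\,b^A}e^{CbD}\big). \tag{3.4.3}$$
Here $|\alpha|+|\beta|=D$ and all $\beta_i\le b$, so there are at most $(b+1)^n(D+1)^{k-1}$ terms. Each $g_{\alpha\beta}$ depends linearly on $P$, is holomorphic in $\tau$, and is bounded by $\|P\|e^{CbD}$ on the unit disc.

*A large space of small polynomials.* Let $\mathcal P_0\subset\mathcal P$ be the subspace where every $g_{\alpha\beta}$ is divisible by $\Pi^D\tau^{C_1bD}$, with $C_1$ a large integer. Its codimension is at most
$$(C+C_1)\,bD\,(b+1)^n(D+1)^{k-1}. \tag{3.4.4}$$
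For $P\in\mathcal P_0$, the maximum principle and (3.4.2) give
$$|g_{\alpha\beta}/q^D|\le\|P\|\,e^{CbD}4^{-C_1bD}\qquad\text{for }|\tau|\le\tfrac14.$$
By (3.4.3),
$$|P(u)|\le\|P\|\,e^{CbD}\big(4^{-C_1bD}+\eta^{\,b^A-CbD}\big).$$

Fix $C_1$ large. Next let $D$ be a fixed power of $b$, large enough that (3.4.4) is at most $M/2$. This is possible because (3.4.4) grows like $D^k$ and $M$ like $D^{k+1}$. Finally take $A$ large. At all our pairs we then have
$$|P(u)|\le\epsilon\|P\|\quad(P\in\mathcal P_0),\qquad\text{with }\epsilon<M^{-3}e^{-bD}.$$

*The determinant.* Suppose that no nonzero $P\in\mathcal P$ vanishes at all the $u$. Then for some $M$ of them, the matrix of values of the monomials has a nonzero integer determinant.

Compute its absolute value in an orthonormal basis of $\mathcal P$ extending one of $\mathcal P_0$. All entries are at most $\sqrt M e^{bD}$, and at least half of the columns have entries at most $\epsilon$. The absolute value is at most
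$$M!\,\big(\sqrt M e^{bD}\epsilon\big)^{M/2}<1,$$
a contradiction. The resulting $P$ is nonzero on $Y$ by the choice of coordinates.

## 4. Proof of 2.3

**4.1.** In this section, a *pair* is a pair $(z,u)$ as in 2.3. Let $Y\subset V$ be an irreducible closed cone of dimension $w\ge1$, and let $L\ge\max(2\log H,\deg Y)$.

Call a set of pairs *thin* if there are $L^C$ values of $z$ and a homogeneous polynomial $P$ of degree at most $L^C$, nonzero on $Y$, such that every pair in the set has $z$ among these values or has $P(u)=0$. Multiplying polynomials, we see that a union of $L^C$ thin sets is thin. We shall prove:

**(4.1.1)** *The set of pairs with $u\in Y$ is thin, with constants independent of $Y$ and $H$.*

This implies 2.3. Indeed, $Y\cap\{P=0\}$ has at most $L^C$ components, and they are cones of dimension $w-1$ and degree at most $L^C$. Start from $Y=V$ and $L=2\log H$, and repeat at most $n$ times. No pair has $u=0$, since $\kappa(F,0)=0$.

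From now on, all pairs have $u\in Y$.

**4.2. Elimination.** Let $k$ and $\Lambda$ be as in 3.4. Let $I\subset\mathcal A^\circ\times Y$ be the set of $(p,v)$ such that $v\wedge p=0$ and $\kappa\ge2$.

For $(p,v)\in I$ and $X\in\mathfrak g$ we have $v\wedge Xp=-Xv\wedge p$. So the fibres of $I\to Y$ have codimension at least $2$ in $\mathcal A^\circ$, and
$$\dim I\le\dim\mathcal A+w-2 .$$

Let $J$ be the set of $(p,v,\lambda)$ with $(p,v)\in I$ and $\lambda(v)=0$. The fibres of $J\to\mathcal A\times\Lambda$ are stable under scaling of $v$. The image therefore has dimension at most
$$\dim\mathcal A+w-3+k(n-1)<\dim(\mathcal A\times\Lambda).$$

The set $J$ is open in a subvariety of $\mathcal A\times Y\times\Lambda$ cut out by a bounded number of quadrics. By Bézout's theorem, the components of the closure of its image have total degree at most $CL$.

Hence there is a polynomial $R(p,\lambda)$ of degree at most $CL$ that vanishes on the image of $J$ but not on $\mathcal A\times\Lambda$. We may take it homogeneous in $p$. Normalize it so that its maximum modulus for $p\in\mathcal A$, $|p|=1$, $|\lambda|\le1$ is $1$.

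Let $\psi(t)\in\mathcal A\setminus\{0\}$ be a holomorphic lift of $\Psi$ near $|t|\le1$, and put
$$r(\zeta,t,\lambda)=R\big(e^{\zeta N}\psi(t),\lambda\big)=\sum_{m\ge0}r_m(\zeta,\lambda)\,t^m .$$
This is a polynomial in $(\zeta,\lambda)$ of degree at most $d$, for some integer $100\le d\le CL$. It is bounded by $e^{CL}$ on the unit polydisc. For every pair,
$$r(z,e^{2\pi iz},\lambda)=0\quad\text{whenever }\lambda(u)=0. \tag{4.2.1}$$

Let $B_0$ be the disc with centre $100i$ and radius $100/8$. By 3.3 there are $z_0\in B_0$ and $|\lambda^0|\le1$ with
$$|r(z_0,e^{2\pi iz_0},\lambda^0)|\ge e^{-L^C}. \tag{4.2.2}$$

All the applications of 3.4 below have $b\le L^C$.

**4.3. The pairs with $Nu=0$ form a thin set.** The element $e^{(z_0-z)N}$ of $G$ fixes $u$. So $(e^{z_0N}\psi(t),u)$ lies in $I$, and $r(z_0,t,\lambda)=0$ whenever $\lambda(u)=0$. Apply 3.4 with $\eta=0$, $\tau=t$ and $\rho=e^{L^C}r(z_0,\tau,\lambda)$. Hypothesis (ii) is (4.2.2).

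It remains to treat the pairs with $y\le H$.

**4.4. The pairs with $y\le8d$ form a thin set.** Let $B_j$ be the disc with centre $iy_j$ and radius $y_j/8$, where $y_j=100(11/10)^j$. The discs with $y_j\le8d$ cover the region in question, and there are at most $C\log L$ of them.

The concentric disc $4B_j$ lies in the upper half-plane and contains $\bar B_{j-1}$. On these discs, $r(z,e^{2\pi iz},\lambda)$ is bounded for $|\lambda|\le1$ by a number $E=e^{L^C}$. Put
$$\sigma_j=\log E-\log\sup_{B_j}|r(z,e^{2\pi iz},\lambda^0)|.$$
By 3.1, $\sigma_{j-1}\ge\theta\sigma_j$. The constant $\theta$ is independent of $j$, since the configurations are homothetic. By (4.2.2), $\sigma_j\le\theta^{-j}\sigma_0\le L^C$.

So 3.4 applies with $\eta=0$ on each $4B_j$, rescaled to the unit disc, to the function $e^{L^C}r(z,e^{2\pi iz},\lambda)$.

**4.5. The Newton polygon.** Let $a_m$ be the maximum of $|r_m|$ on the unit polydisc. Then $a_m\le e^{CL}$, and
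$$|r_m(\zeta,\lambda)|\le a_m\max(1,|\zeta|)^d\max(1,|\lambda|)^d. \tag{4.5.1}$$
By (4.2.2), some $m_0\le L^C$ has $a_{m_0}\ge e^{-L^C}$. We can therefore choose $m_1$, with $m_0\le m_1\le L^C$, such that
$$\sum_{m>m_1}a_me^{-2\pi my}\le e^{-y}\mu(y)\quad(y\ge1),\qquad\text{where }\mu(y)=\max_{m\le m_1}a_me^{-2\pi my}. \tag{4.5.2}$$

**Lemma 4.6.** *For $8d\le y_*\le H$, the pairs with $|y-y_*|\le1$ form a thin set, uniformly in $y_*$.*

**Proof:** Put $z=iy_*+4(d+1)\tau$. For $|\tau|\le1$ we have $y\ge1$ and $|z|\le2H$. By (4.5.1) and (4.5.2), for $|\lambda|\le1$,
$$|r(z,e^{2\pi iz},\lambda)|\le(2H)^d(m_1+2)\,e^{8\pi(d+1)m_1}\mu(y_*)\le e^{L^C}\mu(y_*).$$

For a lower bound, Cauchy's inequality gives $|\zeta_1|\le1$, $|\lambda^1|\le1$ and $t_1$ of modulus $e^{-2\pi y_*}$ with
$$|r(\zeta_1,t_1,\lambda^1)|\ge\mu(y_*).$$
Write $t_1=e^{2\pi iz_1}$ with $0\le\operatorname{Re}z_1<1$. Interpolate the polynomial $\zeta\mapsto r(\zeta,t_1,\lambda^1)$ at $z_1,z_1+1,\dots,z_1+d$. By Lagrange's formula, one of these values has modulus at least
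$$\frac{\mu(y_*)}{(d+1)(2H)^d}\ge e^{-L^C}\mu(y_*).$$
All the interpolation nodes lie over $t_1$ and have $|\tau|\le\frac14$. So 3.4 applies with $\eta=0$ to $e^{L^C}\mu(y_*)^{-1}r(z,e^{2\pi iz},\lambda)$.

**4.7. End of the proof.** The range $y\le H$ contains too many unit intervals to use 4.6 on all of them. We show that only $L^C$ are needed.

For $m\le m_1$ with $a_m\ne0$, put
$$\rho_m(\tau,\lambda)=r_m(8H\tau,\lambda)/a_m .$$
These functions satisfy (i) and (ii) of 3.4 with a common $b$, where $\log H\le b\le L^C$. Take $\eta=1/(8H)$, and choose $1\le T\le L^C$ with
$$(m_1+1)(2H)^de^{-T}\le\eta^{\,b^A}.$$

Call a real number $y$ *critical* if $y=0$, or if two of the nonzero terms $a_me^{-2\pi my}$ with $m\le m_1$ are equal. There are at most $L^C$ critical values.

Suppose that $y$ is at distance at least $T$ from all of them, and let $m$ be the index attaining $\mu(y)$. Every other term of index at most $m_1$ is at most $e^{-T}\mu(y)$. So is the tail, by (4.5.2). Now divide (4.2.1) by $a_mt^m$ and use (4.5.1). For a pair with such a $y\le H$, we obtain
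$$|\rho_m(z/8H,\lambda)|\le\eta^{\,b^A}\max(1,|\lambda|)^d\quad\text{whenever }\lambda(u)=0.$$
This is (3.4.1). Apply 3.4 for each $m$. Apart from a thin set, these pairs have $z$ within distance $1$ of one of $L^C$ points.

The pairs not yet accounted for thus have $y$ within $T$ of a critical value, or within $1$ of one of $L^C$ further values. They are covered by $L^C$ intervals of length $1$. By 4.4 and 4.6 they form a thin set. This proves (4.1.1), and with it Theorems 2.3, 1.1 and 1.4.
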